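\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\Zn}{\mathbb Z_n}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cV}{\mathcal V}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\title{Cutoff for the Thorp Shuffle on Every Even Deck}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
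A Thorp shuffle cuts a deck of $n$ cards into equal halves, pairs the cards in corresponding positions, and orders each pair by a fair coin. We prove that, as $n$ tends to infinity through all even integers, this shuffle has cutoff at
\[
 2\log_2 n
\]
in total variation, relative entropy, and $L^2$. To first order, this is the earliest time at which the number of coins tossed reaches $\log_2 n!$. The bounds available in the literature were $O(\log^4n)$ for general even $n$ and $1600\log_2n$ for powers of two.

The proof does not use the cube structure of the dyadic case. A recursion for routing cycles gives a sharp fourth-moment bound for about $\log_2n$ shuffles. We then obtain a strict gain in every nontrivial representation, by separate arguments for diagrams with a long first row, for boxes in long rows and columns, and for the remaining boxes. The width of the cutoff window is not determined.
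\end{abstract}
\tableofcontents

\section{Introduction and main results}
\subsection{Background}
The exact leading term of the mixing time is known for random transpositions \cite{DS}, for the Gilbert--Shannon--Reeds riffle \cite{BD}, and for adjacent transpositions \cite{Lacoin}. Jiang recently added the overhand shuffle \cite{JiangOverhand}. That work, which reaches the sharp exponent through a recursion on independent smaller permutations, prompted the question treated here: whether cutoff can be proved for another classical physical model, the shuffle of Thorp \cite{Thorp}. In the four models just named, the deck mixes well after it has consumed $\log_2n!$ random bits. We show that the Thorp shuffle has no such surplus.

For $n=2^d$, Morris proved the first polynomial bound, $O(d^{44})$ \cite{Morris08}. It was lowered to $O(d^{29})$ by Montenegro--Tetali \cite{MT}, to $O(d^3)$ by Morris \cite{Morris13}, and to $O(d^{5/3})$ by Jiang \cite{JiangThorp}. A series of OpenAI preprints establishes the order $d$, with the explicit bound $1600d$ \cite{OAI1,OAI6,OAI10}. The first of them leaves open the leading constant, cutoff, and the order for other deck sizes. For general even $n$, the best published bound known to us is Morris's $O(\log^4n)$ \cite{Morris09}. The shuffle also underlies a small-domain cipher \cite{MRS}. Our theorem answers the three questions together.

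Two features of the dyadic case are lost for general $n$. A short run of shuffles no longer splits into independent copies of a smaller shuffle. Also, a single card is never exactly uniform, and its residual bias after $(1+\eps)\log_2n$ steps is too large to be discarded.

\subsection{The model and the theorems}
Let $n$ be even, and identify the positions with $\Zn$. One step has $n/2$ \emph{switches}. The switch with inputs $x$ and $x+n/2$ has outputs $2x$ and $2x+1$, and an independent fair coin decides which input goes to which output. Let $\mu_t$ be the law of the permutation after $t$ steps, and let $U_n$ be uniform on $\Sn$. Put
\[
 d_n(t)=\tfrac12\sum_\sigma|\mu_t(\sigma)-U_n(\sigma)|,\qquad
 H_n(t)=\sum_\sigma\mu_t(\sigma)\log(n!\mu_t(\sigma)),\qquad
 \chi_n^2(t)=n!\sum_\sigma\mu_t(\sigma)^2-1.
\]
These do not depend on the initial order, and $2d_n(t)^2\le H_n(t)\le\chi_n^2(t)$.

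\begin{theorem}[Cutoff]\label{thm:main}
For every $\eps>0$ there is $c>0$ such that, for all sufficiently large even $n$,
\[
 \chi_n^2(t)\le n^{-c}\qquad\text{if }t\ge(2+\eps)\log_2n.
\]
If $t\le2\log_2n-3$, then $d_n(t)\ge1-(e/\sqrt8)^n$. Hence the mixing time in each of the three distances is $(2+o(1))\log_2n$.
\end{theorem}

\begin{corollary}[No loss of entropy]\label{cor:entropy}
If $t/\log_2n\to u$, then $H_n(t)/\log n!\to\max(0,1-u/2)$.
\end{corollary}

\subsection{Plan of the proof and sources of ideas}
Put $d=\lceil\log_2n\rceil$, and let $T$ be the group-algebra element of one step. If $f_\lambda$ is the dimension of the irreducible representation $S^\lambda$, then Plancherel's formula reads
\begin{equation}\label{eq:planch}
 \chi_n^2(t)=\sum_{\lambda\ne(n)}f_\lambda\norm{T^t}_{2,\lambda}^2.
\end{equation}
Section~\ref{sec:cycles} shows that $T^d$, acting on $k$ labeled cards, has Schatten $4$-norm $n^{o(k)}$. This is the critical estimate at time $2d$. The remaining sections make the terms of \eqref{eq:planch} small.

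Section~\ref{sec:sparse} treats diagrams with at most $n^{1-\eps_1}$ boxes below the first row. We expand according to the first and last interaction of each card, so that the residual one-card bias is carried through the entire run. Every other diagram is split into a \emph{hook}, formed by its first $n^a$ rows and columns, and a \emph{core}. Section~\ref{sec:local} shows that a short run makes a vector nearly symmetric on intervals, and Section~\ref{sec:hook} turns this into a gain from the hook. Section~\ref{sec:core} gains from the core. There a small part of the first $d$ steps is reserved for contraction, and the rest of the network is shown to compensate for it.

Several tools have close predecessors in the dyadic case. Counting routings by alternating cycles goes back to the Bene\v s network \cite{Benes}. The resulting density formula, the exposure argument of Lemma~\ref{lem:tail}, and the cancellation of isolated cards appear in \cite{OAI6}. Signed tensors with marked positions, their domination by product densities, and normalization by an inverse square root appear in \cite{OAI10}, building on \cite{BR}. Lemma~\ref{lem:readers}(a) is a network analogue of the permanent inequality of Carlen--Lieb--Loss \cite{CLL}. We prove the versions we need, and use no theorem from \cite{JiangOverhand,OAI1,OAI6,OAI10}.

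\section{Elementary tools and external inputs}
We write $\norm\cdot$ for the operator norm and $\norm\cdot_p$ for unnormalized Schatten norms. A further subscript names the representation. The norms $\norm\cdot$, $\norm\cdot_2$, $\norm\cdot_4$ do not decrease when a matrix is replaced by a nonnegative entrywise majorant. Kernels are written $Y(y,x)$, with $x$ the start. The set of ordered $k$-tuples of distinct positions is $\Omega_k$. The symbol $n^{o(k)}$ means $n^{\eps_nk}$ with $\eps_n\to0$ uniformly in $k$; it absorbs $d^{O(k)}$. The deck is always large compared with all fixed parameters.

\subsection{Paths and contacts}
A path of length $s$ from $x$ ends at $2^sx+\xi$, where $0\le\xi<2^s$. These endpoints form the \emph{cone} of $x$. The one-card kernel $p_s$ is doubly stochastic, and
\begin{equation}\label{eq:onecard}
 |p_s(y,x)-1/n|\le2^{-s}.
\end{equation}
In particular $p_s\le2/n$ for $s\ge d$, and $p_s\ge1/(2n)$ for $s>d$. Write $2^sx+\xi=y+nw$ with $x,y\in[0,n)$. We call $w\in[0,2^s)$ the \emph{word} of the path. Its binary digits record which input of its switch the path uses at each step. If $2^s\le n$, then $|w-2^sx/n|<1$.

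Two paths have a \emph{contact} if they use the same switch at the same step. A contact between actual cards is a \emph{meeting}. We also use particles that are \emph{active} only during prescribed intervals of steps. The \emph{weight} of a family of $k$ paths is $2^{-ks}$ times a factor for each contact between two active particles. The factor is $2$ if they use different inputs and different outputs, and $0$ otherwise. With all particles always active, this is the law of $k$ cards. In general, the weight is at most the probability of the family in the process where active particles obey the coins of the network and inactive ones toss private coins.

Suppose $2^s\le n$. Then a path is determined by its endpoints. Two cards meet at most once, since otherwise one could exchange their paths between the meetings. Moreover,
\begin{equation}\label{eq:iso}
 \text{any $\ell$ cards have at most $\tfrac12\ell\log_2\ell$ meetings with each other.}
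\end{equation}
Indeed, let a walker follow these $\ell$ paths and toss a coin at each of their meetings. Its endpoint determines its route, so its expected number of tosses is at most $\log_2\ell$. Summing over the $\ell$ starts counts each meeting twice.

\subsection{Every coin has two readers}
\begin{theorem}[Established inequalities]\label{thm:ext}
\begin{enumerate}[label=(\roman*)]
\item \emph{(Finner \cite{Finner}.)} Let $F_i\ge0$ be functions of finitely many independent variables, each variable being an argument of at most two of them. Then $\E\prod_iF_i\le\prod_i(\E F_i^2)^{1/2}$.
\item \emph{(Lieb \cite{Lieb}, Ando \cite{Ando}.)} The map $(A,A')\mapsto A^{1/2}\otimes A'^{1/2}$ is jointly concave on positive semidefinite matrices.
\end{enumerate}
\end{theorem}

\begin{lemma}[Network inequalities]\label{lem:readers}
Let $\sigma$ be the permutation produced by $s$ steps. Parts (a) and (b) also hold for a backward run.
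\begin{enumerate}[label=(\alph*)]
\item If $F_i\ge0$ depend on the final positions of disjoint sets of cards, then $\E\prod_iF_i\le\prod_i(\E F_i^2)^{1/2}$.
\item For $F\ge0$ on $\Zn$ and $S\subset\Zn$, we have $\E\prod_{x\in S}F(\sigma x)\le\prod_{x\in S}\E F(\sigma x)$.
\item For matrices $A_x\succeq0$, we have $\E\bigotimes_yA_{\sigma^{-1}y}^{1/2}\preceq\bigotimes_y\big(\sum_xp_s(y,x)A_x\big)^{1/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In one step each coin moves two cards. By Theorem~\ref{thm:ext}(i), the product of the square roots of the conditional expectations of the $F_i^2$ is therefore a supermartingale. This gives (a). For (b), induct on $s$ using $uv\le((u+v)/2)^2$ at each meeting. For (c), induct using
$\frac12(A^{1/2}\otimes A'^{1/2}+A'^{1/2}\otimes A^{1/2})\preceq\bar A^{1/2}\otimes\bar A^{1/2}$, where $\bar A=(A+A')/2$.
\end{proof}

\subsection{Cutting and forests}
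In a run of $s$ steps, the cone of a switch at step $j$ is the arc of $2^{s-j+1}$ final positions that it can reach.
\begin{lemma}[Cutting into arcs]\label{lem:cut}
Let $2^s\le n$, and partition $\Zn$ into $q$ arcs. Call a switch internal if its cone lies in one arc. Then $T^s=b\nu$ with $b=\prod_Jb_J$, where:
\begin{enumerate}[label=(\alph*)]
\item $b_J$ is a product of factors $(1+\tau)/2$, with one transposition $\tau$ of the arc $J$ for each of its internal switches, and these transpositions connect the cone of each such switch;
\item $\nu$ is a probability measure on permutations that move every card within its cone;
\item $b\sigma_0\le2^{q2^s}T^s$ coefficientwise, for a fixed permutation $\sigma_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every switch downstream of an internal switch is internal, so the other switches may be executed first. Name each wire by its final position when all coins are zero. Each switch then becomes a fair transposition. Let $\nu$ be the law with the internal coins set to zero, and $\sigma_0$ the permutation with all coins zero. A given position lies in the cones of fewer than $2^s$ switches, so at most $q2^s$ switches are not internal.
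\end{proof}

\begin{lemma}[Forest bound]\label{lem:forest}
Consider at most $k$ particles with active intervals, over $s\le2d-2$ steps. Suppose $\ell$ of them are \emph{listed}, and start independently from subprobability laws with all atoms at most $\pi$, where $2sk\pi\le1$. The others either start independently at random, or have prescribed paths on which we condition. Join two particles if they have a contact; alternatively, join them only for contacts at which both are active. Fix $g\ge2$. The families in which the component of every listed particle has size at least $g$, or contains an unlisted particle, have total weight at most
\[
 (C_gs)^\ell(2sk\pi)^{(1-1/g)\ell}.
\]
\end{lemma}
\begin{proof}
Let $j(a)$ be the first step by which the component of the listed particle $a$ has the stated property. Fix these times, in at most $s^\ell$ ways. Two active particles meet at most twice, so $a$ has at most $2g$ active contacts through step $j(a)$. Making $a$ inactive through that step therefore costs a factor at most $4^g$. Now pass to the dominating process. Through step $j$, the particles with $j(a)=j$ are independent of each other, of the unlisted particles, and of those with $j(a)<j$. A fraction at least $1-1/g$ of them have parents in a forest of contacts, in which the unlisted and earlier particles serve as roots. Each parent and contact step can be chosen in at most $sk$ ways, and the contact then has probability at most $2\pi$. Sum over the sets of particles having parents, and multiply over $j$.
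\end{proof}

\section{Routing cycles and fourth moments}\label{sec:cycles}
Consider two runs, or \emph{replicas}, on the same $k$ labels. Let $M_j$ and $M'_j$ be their matchings of labels that meet at step $j$. Let $\cC$ be the total number of cycles in the graphs $M_j\cup M_j'$, a double edge counting as a cycle.

\subsection{The sharp exponential moment}
A \emph{partial network} consists of $k$ cards with given starts and a run in which all coins are fixed, except at some \emph{live} switches. Both inputs of a live switch must be occupied by these cards. For partial networks, only live meetings enter $M_j,M_j'$. Let $z_s\le s/2$ be the least constant such that
\[
 \E\,2^{\cC}\le2^{z_sk}
\]
for every even $n\ge2^s$, every $k$, and every two independent partial networks of length $s$.

\begin{proposition}[Cycle recursion]\label{prop:z}
As $s\to\infty$, $z_s=o(s)$.
\end{proposition}
\begin{proof}
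Fix $K$ and split the run into windows of $K$ steps. An incomplete last window has at most $Kk$ cycles. In each window and replica, partition the final positions into arcs with lengths in $[2^K,2^{K+1})$. Under a random rotation of the arcs, a switch at step $j$ of the window fails to be internal with probability at most $2^{1-j}$. So we can fix arcs for which at most $k$ live switches are not internal. We omit their meetings, losing at most $2k$ cycles per window. Let $\cC_i$ count the remaining cycles in window $i$. A \emph{piece} of window $i$ is a maximal set of cards that end the window in a common arc in each replica.

\emph{Leaders.} Given both runs, select each card as a leader with probability $\eta=K^{-1/2}$. In a piece of size $p$, each card meets at most $p$ others per replica, and $p(1-\eta)^p\le1/\eta$. Hence some set $\mathcal L$ of leaders satisfies
\begin{equation}\label{eq:leaders}
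 s|\mathcal L|+\#\{\text{meetings inside pieces without a leader}\}\le2sk/\sqrt K.
\end{equation}
Declare a card \emph{frozen} up to and including the last window in which its piece has a leader. Let $N_{r,i}$ count the live meetings of replica $r$ in window $i$ that involve a frozen card. By symmetry, at the cost of a factor two, we may restrict to $\sum_iN_{2,i}\le\sum_iN_{1,i}$. Let $m_i$ count the retained meetings of replica $2$ whose cards end window $i$ in the same arc of replica $1$. These meetings lie inside pieces, so
\begin{equation}\label{eq:mi}
 \sum_im_i\le\sum_iN_{1,i}+2sk/\sqrt K.
\end{equation}

Fix replica $2$. The frozen parts of replica $1$ are determined by the following data: the leaders and their paths, and for each card its last frozen window, a leader in its replica-$2$ arc in that window, and its position in that leader's replica-$1$ arc. Here we use that endpoints determine paths. By \eqref{eq:leaders}, there are at most $2^{2sk/\sqrt K+C(K+\log s)k}$ possible data. Fix one choice. Let $\mathcal F_i$ be the event that the frozen cards follow their prescribed paths in window $i$. We claim that
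\begin{equation}\label{eq:window}
 \E\big[2^{\cC_i-m_i/2+N_{1,i}/2}\1_{\mathcal F_i}\bigm|\text{earlier windows}\big]\le2^{z_Kk/2}.
\end{equation}

\emph{One window.} The data determine $N=N_{1,i}$, and $\mathcal F_i$ has conditional probability at most $2^{-N}$. Condition on $\mathcal F_i$ and on the coins that are not internal. This fixes the sets $I$ of cards ending in the various arcs, and hence $m_i$. These sets evolve independently. Give each card a uniform sign $e_a^j$ at each step of the window. Expanding the product shows that
\[
 2^{\cC_i}=\E_e\prod_j\prod_{ab\in M_j}(1+e^j_ae^j_b)\prod_{ab\in M'_j}(1+e^j_ae^j_b).
\]
Average the first product over replica $1$, obtaining $\prod_IF_I(e_I)$. The second product is the density of the law under which cards matched in $M'_j$ share one fair sign. Each such sign is read by at most two of the $F_I$. Under this law, $e_I$ has density at most $2^{m_I}$, where $\sum_Im_I=m_i$. Theorem~\ref{thm:ext}(i) bounds the conditional mean of $2^{\cC_i}$ by $2^{m_i/2}\prod_I(\E_eF_I^2)^{1/2}$.

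Now $\E_eF_I^2$ is the mean of $2^{\cC}$ for two independent copies of the conditioned system on $I$. A cycle through a frozen card uses a frozen meeting of the first copy, so there are at most $N$ such cycles in total. The other cycles belong to partial networks of length $K$. Thus $\prod_I\E_eF_I^2\le2^{N+z_Kk}$, and \eqref{eq:window} follows.

Multiply \eqref{eq:window} over the windows, use \eqref{eq:mi}, and sum over the data. This gives
\[
 z_s\le\frac sK\Big(\frac{z_K}2+2\Big)+\frac{3s}{\sqrt K}+C(K+\log s).
\]
Let $s\to\infty$ and then $K\to\infty$. The number $\limsup z_s/s$ is at most half of itself.
\end{proof}

\subsection{A tail bound with constant cost per card}
\begin{lemma}\label{lem:tail}
Let $2^s\le n$. Fix replica $1$, and let replica $2$ be an ordinary run from any start. Then $\E\,2^{\cC/256}\le C^k$.
\end{lemma}
\begin{proof}
Let $J$ be a large power of two, let $2J<j\le4J$, and condition on the first $J$ steps. Let $c_j$ count the cycles at step $j$ with at most $J^2$ cards. Longer cycles, and the boundedly many small $j$, contribute $O(k)$ in total.

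Explore the cycle of a card $a$ as follows. Reveal the path of its $M_j$-partner through step $j$. From the other input of that switch, trace backward to time $J$. If the card found is not $a$, repeat with its $M_j$-partner. Call the exploration successful if $a$ is found within $J^2$ traces, and the last trace uses at least $J/4$ unrevealed coins. There is at most one path from $a$ to a given input. So, whatever was revealed before, success has probability at most $J^22^{-J/4}$.

By \eqref{eq:iso}, each short cycle has a card that meets at most $2\log_2J$ cards of that cycle. Keep each cycle with probability $1/4$. With probability at least $1/2$, the chosen card of a kept cycle shares at most half of its switches at steps $J+1,\dots,j-1$ with other kept cycles. So there is a set $A$ of at least $c_j/8$ cards whose successive explorations all succeed. Therefore
\[
 \E\,2^{Jc_j/64}\le\sum_A(J^22^{-J/8})^{|A|}\le\exp(kJ^22^{-J/8}).
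\]
By H\"older's inequality, the same conditional bound holds for $2^{\sum_{2J<j\le4J}c_j/128}$. These bounds multiply along $J,4J,16J,\dots$. Cauchy--Schwarz combines the two such sequences.
\end{proof}

\subsection{The fourth moment}
Let $Z=(Z_0,\dots,Z_s)$ be the trajectory of the set occupied by $k$ cards. For $F=F(Z)\ge0$, define $T_F^s(y,x)=\E_x[F;\text{the cards end at }y]$ on $\Omega_k$. Below, $Z_0$ is uniform.

\begin{proposition}[Weighted fourth moment]\label{prop:fourth}
For all $s$ and $k$,
\begin{equation}\label{eq:fourth}
 \norm{T_F^s}_4^4\le n^{o(k)}\max(1,n2^{-s})^k\,\E\big[\E(F^2\mid Z_0)^2\big].
\end{equation}
If $s\ge d$ and $F\le1$, then also
\begin{equation}\label{eq:threehalves}
 \norm{T_F^s}_4^4\le n^{o(k)}(\E F^2)^{3/2}(n/k)^{k/4}.
\end{equation}
\end{proposition}
\begin{proof}
The entry $X(y,y')$ of $X=T_F^s(T_F^s)^*$ is a sum over pairs of path families with a common start and ends $y,y'$. Put $s_0=\min(s,d-3)$, and count $\cC$ over the first $s_0$ steps. Construct such a pair backward. At steps $j>s_0$, run the replicas independently. At a step $j\le s_0$, the two predecessors of a card, one in each replica, must lie within $n/8$ of each other, so either determines the other. Cards at a common switch have opposite predecessors. Hence each component of $M_j\cup M'_j$ has at most two continuations, which are opposite for every card. Choose between them by a fair coin, and stop if the choice is impossible. This defines a subprobability $\mathsf q$ on pairs. The number of components is $k-|M_j|-|M'_j|$ plus the number of cycles. So
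\begin{equation}\label{eq:routing}
 \text{weight of the pair}=2^{-ks_0}\,2^{\cC}\,\mathsf q(\text{pair}).
\end{equation}
Suppose $F$ vanishes unless $Z_0\in\mathcal X$. By Cauchy--Schwarz,
\[
 X(y,y')^2\le2^{-ks_0}\,\mathsf q(Z_0\in\mathcal X)\sum_{\text{pairs}}\text{weight}\cdot2^{\cC}F(Z)^2F(Z')^2.
\]
Given $Z$ and $Z'$, the replicas are independent partial networks. Sum over $y,y'$ and apply Proposition~\ref{prop:z}. This proves \eqref{eq:fourth}, with the additional factor $\max_{y,y'}\mathsf q(Z_0\in\mathcal X)$.

Let $s\ge d$, let $S$ be a $k$-set, and put $u_j(v)=\sum_{x\in S}p_j(v,x)$. The product of $u_j^{1/2}$ over the positions in replica $1$ is a supermartingale in the backward construction. For matched cards this is the arithmetic--geometric mean inequality. Each component has at most two cards unmatched in $M_j$, and Cauchy--Schwarz handles them. Hence $\mathsf q(Z_0=S)\le(2k/n)^{k/2}$.

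Put $p=\E F^2$ and $\mathcal X=\{S:\E(F^2\mid Z_0=S)>\theta\}$, so that $|\mathcal X|\le\binom nkp/\theta$. Splitting $F$ according to whether $Z_0\in\mathcal X$ gives the bound $n^{o(k)}\big(p\theta+p^2\theta^{-1}(n/k)^{k/2}\big)$. Optimize $\theta$.
\end{proof}

We often use the following extension. Suppose an operator has blocks $\E_x[M_Z;\text{end}=y]$, where the matrix $M_Z$ depends only on $Z$. Expanding the trace of the fourth power shows that
\begin{equation}\label{eq:blocks}
 \text{its Schatten $4$-norm is at most }\norm{T^s_F}_4,\qquad F(Z)=\norm{M_Z}_2.
\end{equation}

\section{Diagrams with a long first row}\label{sec:sparse}
\begin{proposition}\label{prop:sparse}
Fix $\eps_1\in(0,1)$ and put $m=\lfloor\eps_1d/40\rfloor$. There is $c>0$ such that
\[
 f_\lambda\norm{T^{2d+5m}}_{2,\lambda}^2\le n^{-ck}\qquad\text{whenever }1\le k=n-\lambda_1\le n^{1-\eps_1}.
\]
\end{proposition}
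Put $\kappa=10dk/n\le2^{-30m}$, $L=d+2m$, $t=2L$, and $t_1=d+m$. By the branching rule, $S^\lambda$ occurs in $\ell^2(\Omega_k)$ at least $f_\lambda/\binom nk$ times. Its isotypic component, viewed inside $\ell^2(\Zn^k)$, is orthogonal to every function that omits a coordinate. Let $P$ project onto this component. Since $\binom nk\kappa^k\le n^{o(k)}$, it suffices to prove
\begin{equation}\label{eq:sparsegoal}
 \norm{PT^tPT^m}_2^2\le\kappa^kn^{-ck}.
\end{equation}

\subsection{Expansion by first and last contacts}
Extend the weight multilinearly to formal combinations of active intervals, with $[r,s]=\varnothing$ if $r>s$. A \emph{left zone} $[r,r')$ is either $[1,t_1]$ or one later step. A \emph{right zone} $(s',s]$ is either $(t-t_1,t]$ or one earlier step. For every particle, use the identity
\[
 [1,t]=\varnothing+\sum_{\text{left and right zones}}\big([r,s]-[r',s]-[r,s']+[r',s']\big).
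\]
Summands with $r>s$ vanish. This writes $T^t$ as a sum of $d^{O(k)}$ terms. In each term, a particle has a \emph{span} $[r,s]$, or the empty span. By cancellation, a path family contributes only if each particle with nonempty span has a contact in each of its two zones. The step of such a contact must lie in the spans of both particles.

Before and after its span, a particle moves by a free kernel $p_j$. Between the projections $P$, we may replace $p_j$ by $p_j-1/n$, and we do so whenever $j\ge t_1$. By \eqref{eq:onecard}, the new kernel is at most $2\cdot2^{d-j}p_j$ in absolute value. Let $\gamma_a$ be the product of the factors $2^{d-j}$ so obtained for particle $a$. Call $a$ \emph{regular} if both its zones are the long ones. Otherwise $\gamma_a\le2^{-m}$, and for an empty span $\gamma_a\le1/n$.

Now take absolute values. Fix an integer $g\ge30$ with $n^{2/g}\le2^m$. In each of the halves $[1,L]$ and $(L,t]$, call a particle \emph{heavy} if its component of active contacts has size at least $g$, and \emph{light} otherwise. Fix the active intervals and the two heavy sets. We are left with $d^{O(k)}$ nonnegative kernels
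\[
 W=\Big(\prod_a\gamma_a\Big)W_2W_1,
\]
where $W_i$ is the weight on half $i$, restricted by the required contacts and the heavy set. It suffices to bound each $\norm{WT^m}_2^2$ as in \eqref{eq:sparsegoal}. Let $u$ count the particles that are irregular, or heavy in some half.

\subsection{Many irregular or heavy particles}
\begin{lemma}\label{lem:many}
$\norm W_2^4\le n^{o(k)}\kappa^{2k}2^{-mu}$.
\end{lemma}
\begin{proof}
Let $U$ be the one-card kernel with all entries $1/n$. A particle with empty span contributes $O(\gamma_a^4)=O(n^{-4})$ and may be removed. Call a particle \emph{confined} if its span lies in one half. In the other half it moves by $p_L\le2U=2U^2$. So we may attach a factor $U$ to its own half, at the middle time. Apply $\norm{W_2W_1}_2\le\norm{W_2}_4\norm{W_1}_4$ after this change.

The fourth power of each norm is a sum over four replicas. Replicas $1,2$ share their starts, as do $3,4$. Replicas $2,3$ share their ends, as do $4,1$. For a confined particle, the sharing at the middle time is absent.

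\emph{Light particles.} Their interaction factors total at most $C^k$. Drop these factors and fix all heavy paths. A light particle confined to the first half has a contact at the last step $s$ of its span. In replica $2$, expose these particles last, in decreasing order of $s$. If one of them hits no exposed path at its step $s$, then a later particle with the same $s$ is at the same switch. So at least half of them hit an exposed path. By \eqref{eq:onecard}, each hit has conditional probability at most $\kappa2^{(d-s)_+}$. Replica $4$ is the same. The second half is treated by reversing time, with $s$ replaced by $t-r+1$.

Next sum the other light paths in replicas $2$ and $4$, using $p_L\le2/n$. Up to $C^k$, all light paths in replicas $1$ and $3$ are now independent with uniform starts. Each must have a contact. Lemma~\ref{lem:forest} gives $\kappa^{1/2}$ per particle in each of these replicas. Up to $d^{O(k)}$, an unconfined light particle thus contributes $\kappa$, and a confined one contributes $\kappa^24^{(d-s)_+}$.

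\emph{Heavy particles.} Let $H$ consist of the unconfined heavy particles that are active throughout the half, and let $H'$ be the other heavy particles. Every member of $H'$ is confined, or is inactive for at least $t_1$ steps at the outer end of the half. Up to a factor two, it therefore has a factor $U$ at its start or end.

Given the paths of $H$, let $M_Z$ be the kernel of $H'$, including the condition that all heavy components have size at least $g$. It depends only on the set trajectory $Z$ of $H$. Given the coins, each particle has a doubly stochastic kernel in the dominating process. So the entries of $M_Z$ are at most $n^{-|H'|}$, and $F^2=\norm{M_Z}_2^2$ is at most the weight of the heavy condition from uniform starts. Lemma~\ref{lem:forest} gives
\[
 \max F^2\le d^{O(k)}\kappa^{(1-1/g)|H'|},\qquad \E F^2\le d^{O(k)}\kappa^{(1-1/g)(|H|+|H'|)}.
\]
Normalize $F$ by the first bound, and apply \eqref{eq:blocks} and \eqref{eq:threehalves}. Since $(k/|H|)^{|H|}\le e^k$, the heavy particles contribute at most $n^{o(k)}\kappa^{6|H|/5}(\kappa^22^m)^{|H'|}$.

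An unconfined particle thus contributes at most $\kappa$ in each half. It gains a further $2^{-m}$ if it is heavy or irregular. A confined particle has $\gamma_a\le2^{-(d-s)-4m}$ with $s\le d+2m$. Together with $\gamma_a^4$, it contributes at most $\kappa^22^{-m}$.
\end{proof}

\subsection{Almost all particles regular and light}
\begin{lemma}\label{lem:few}
If $u\le\beta k$ and $\beta\le1/120$, then $\norm{WT^m}_2^2\le n^{o(k)+C\beta k}\kappa^k2^{-mk/80}$.
\end{lemma}
\begin{proof}
Drop all interaction factors, at a cost $C^kn^{C\beta k}$. This replaces $W_i$ by the kernel $N_i$ of independent particles, restricted to the event that at least $(1-\beta)k$ of them have a contact. For $N_1$, these contacts lie in $[1,t_1]$. The entries of $N_i$ are at most $(2/n)^k$. By Lemma~\ref{lem:forest}, their sum is at most $n^{k+o(k)}\kappa^{(1-\beta)k/2}$. Both bounds also hold for $N_1T^m$. In particular, $\norm{N_2}_2^2\le n^{o(k)}\kappa^{(1-\beta)k/2}$.

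For an entry $(y,x)$ of $N_1T^m$, join $a$ and $b$ if some path from $x_a$ to $y_a$ has a contact with some path from $x_b$ to $y_b$. Each pair of endpoints has $O(2^{3m})$ paths. If $(x_a,y_a)$ is uniform, then $a$ is joined to a given $b$ with probability $O(d2^{6m}/n)$.

If at least $9k/10$ particles lie in components of size at least four, the graph contains a forest with at least $2k/3$ edges. These entries contribute at most $C^k(2^{6m}\kappa)^{2k/3}\le C^k\kappa^{k/2}2^{-mk}$ to $\norm{N_1T^m}_2^2$.

Otherwise there are at least $k/30$ components of size at most three. At least $k/40$ of them must contain a contact. Run $m$ true steps from $x$, and complete each path uniformly to $y$. The entry is at most $(2/n)^k$ times the probability of these contacts. For two particles, the law is at most twice the independent law, under which each path has probability at most $2^{-3m}$. At any time in $[m,m+t_1]$, only $O(2^{2m})$ of the paths from $x_a$ to $y_a$ visit a given position. So a small component contains a required contact with probability $O(d2^{-m})$. By Lemma~\ref{lem:readers}(a), the entry is at most $n^{-k+o(k)}2^{-mk/80}$. Multiply by the sum of the entries, and use $\norm{N_2N_1T^m}_2\le\norm{N_2}_2\norm{N_1T^m}_2$.
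\end{proof}

Choose $\beta$ small compared with $\eps_1$. Lemma~\ref{lem:few} for $u\le\beta k$ and Lemma~\ref{lem:many} for $u>\beta k$ prove \eqref{eq:sparsegoal}, and hence Proposition~\ref{prop:sparse}.

\section{Local symmetry after a short run}\label{sec:local}
\subsection{Hooks, cores, and signed tensors}
Fix $D\ge1$ and put $\cV=\mathbb C^D\oplus\mathbb C^D$. Permutations act on $\cV^{\otimes s}$ by permuting factors, with the sign of the permutation induced on the factors from the second summand. A \emph{density} is a block-diagonal positive matrix of trace at most one. A \emph{product vector} has unit factors, each lying in one summand. Schur--Weyl duality in each summand gives
\[
 \cV^{\otimes s}=\bigoplus_\theta\mathcal U_\theta\otimes I_\theta,\qquad
 I_\theta=\operatorname{Ind}\big(S^{\theta^+}\otimes(S^{\theta^-}\otimes\operatorname{sgn})\big).
\]
Here $\theta=(\theta^+,\theta^-)$ is a pair of partitions with at most $D$ parts each and total size $s$. The space $\mathcal U_\theta$ carries an irreducible representation $\pi_\theta$ of the block-diagonal matrices. Let $Q_\theta$ project onto this summand, and put $h(\theta)=\prod_i(s/\theta_i)^{\theta_i}$, the product running over all parts.

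For $\lambda\vdash n$, let $\theta^+$ be its first $D$ rows, and let $\theta^-$ list the first $D$ columns of what remains. The rest of the diagram is the \emph{core} $\tau$. Write $k=|\tau|$ and $h=h(\theta)$. Let
\[
 \cH=\bigoplus_{x\in\Omega_k}\cV^{\otimes(\Zn\setminus x)}.
\]
Permutations of the $k$ labels commute with $\Sn$ on this space. Let $P_\tau$ be their isotypic projection of type $\tau$. Let $\cH_\theta\subset\cH$ be one copy of the module induced from $I_\theta$. Its blocks have dimension $\dim I_\theta\le h$. By the Littlewood--Richardson rule, $S^\lambda$ occurs in $\operatorname{Ind}(I_\theta\otimes S^\tau)$. Hence $f_\lambda\le\binom nkhf_\tau$, and for every group-algebra element $Y$,
\begin{equation}\label{eq:transfer}
 f_\lambda\norm Y_{p,\lambda}^p\le\binom nkh\,\norm{YP_\tau}_{p,\cH_\theta}^p.
\end{equation}
Expanding the trace over blocks and using \eqref{eq:fourth} gives
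\begin{equation}\label{eq:crude}
 \norm{T^s}_{4,\cH_\theta}^4\le h\,n^{o(k)}\qquad(s\ge d).
\end{equation}
We also have, for $D\ge6$,
\begin{equation}\label{eq:dims}
 f_\lambda\ge(D/2e)^k,\qquad 2^kh\ge2^{\,n-\max(\lambda_1,\lambda_1')}.
\end{equation}
For the first bound, if $k\ge1$, keep the first $D+\tau'_1$ rows and $D+\tau_1$ columns. This subdiagram has some number $N\ge k$ of boxes, and its hooks have length at most $2N/D$. Apply the hook formula. The second bound holds because all parts of $\theta$ but the largest are at most $(n-k)/2$.

Now partition $\Zn$ into $N$ blocks, and let $G$ be the subgroup preserving each block. Let $E_M$ be the central projection of $G$ onto its irreducibles of dimension at most $M$. A \emph{local type} $\vartheta$ assigns a pair $\vartheta_I$ to each block. It defines a projection $Q_\vartheta$ on $\cH$ that commutes with $G$. Put $h(\vartheta)=\prod_Ih(\vartheta_I)$ and $\Delta_N=\exp\{CD^3N\log(2D+n/N)\}$.

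\begin{lemma}[Product domination]\label{lem:tensor}
\begin{enumerate}[label=(\alph*)]
\item For every density $\rho$, $\norm{\pi_\theta(\rho)}\le1/h(\theta)$, with equality at $\rho_\theta=\operatorname{diag}(\theta/s)$.
\item There are at most $\Delta_N$ local types. Each block of $Q_\vartheta$ has rank at most $\Delta_Nh(\vartheta)$.
\item On $\cH$ we have $E_M\preceq\bigoplus_xQ_x$. Here the projection $Q_x$ depends only on the set of $x$, and is dominated by $M\Delta_N$ times an average of projections onto product vectors.
\end{enumerate}
\end{lemma}
\begin{proof}
The top eigenvalue of $\pi_\theta(\rho)$ is $\prod_i\rho_i^{\theta_i}$, with the eigenvalues ordered within each summand. This gives (a). Weyl's formula gives $\dim\mathcal U_\theta\le(s+1)^{D^2}$, and (b) follows by concavity of the logarithm.

A constituent of $I_\theta$ contains $\theta^+$ and the transpose of $\theta^-$, and has at most $D^2$ further boxes. Outside the $D\times D$ corner, the hook of a box $(i,j)$ of $\theta^+$ has length at most $\theta_i^+-j+1+3D^2$, and similarly for $\theta^-$. So the constituent has dimension at least $h(\theta)(s+2D)^{-CD^3}$. Therefore $E_M$ is dominated by the sum of those $Q_\vartheta$ with $h(\vartheta)\le M\Delta_N$. Finally, average $(u\rho_\theta u^*)^{\otimes s}$ over block-diagonal unitaries $u$. The result is an average of product projections. By Schur's lemma and (a), it dominates $Q_\theta/(h(\theta)\dim\mathcal U_\theta)$. Enlarging $C$ gives (c).
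\end{proof}

\subsection{Contraction of the labels}
\begin{lemma}\label{lem:labels}
Let $K\le d-3$, and let the blocks be intervals of length at most $2^K$. On $\cH$ or on $\ell^2(\Omega_k)$, let $Q=\bigoplus_yQ_y$ be a projection commuting with $G$, where $Q_y$ depends only on the set of $y$. Suppose $Q$ fixes the number $k_I$ of labeled cards in each interval, and its ranks, summed over sets, total at most $\Delta$. Then, with absolute constants,
\[
 \norm{(1-E_M)QT^K}\le C^k(\Delta^3/M)^c.
\]
\end{lemma}
\begin{proof}
Split $X=T^K(T^K)^*$ according to whether the two path families have $\cC\le v$. By Lemma~\ref{lem:tail} and Schur's test, the part with $\cC>v$ has norm at most $C^k2^{-v/256}$. By \eqref{eq:routing}, the blocks of the other part $X_0$ have norm at most $2^{v-Kk}$. They move each card by less than $2^K$.

The range of $Q$ is $\mathbb C^{\Delta'}\otimes\ell^2(\mathfrak S_k)$, with $\Delta'\le\Delta$. On the second factor, $G$ acts through left multiplications by $G_0=\prod_I\mathfrak S_{k_I}$. So $(1-E_M)Q$ is dominated by the projection $P'$ onto the irreducibles of $G_0$ of dimension greater than $M/\Delta$.

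The operator $QX_0Q$ is a $\Delta'\times\Delta'$ matrix over the group algebra of $\mathfrak S_k$. Each entry is supported on a union of cosets $G_0\pi$ of total size at most $(5\cdot2^K)^k$. By Plancherel's formula on $G_0$, one coset contributes at most $|G_0|2^{v-Kk}(\Delta/M)^{1/2}$ to the norm after applying $P'$. Hence $\norm{P'QX_0Q}\le5^k2^v(\Delta^3/M)^{1/2}$. Take $2^v=(M/\Delta^3)^{1/4}$.
\end{proof}

\subsection{Small blocks}
For the rest of this section, put $l=n-\lambda_1$ and $\Xi=l\log(en/l)$.
\begin{lemma}\label{lem:small}
For all small $\eta>0$ and all $C_2\ge1$, there are $c,C,\eps_1>0$ with the following property. If $l\ge n^{1-\eps_1}$, then there are $K\le C\log(en/l)$ and a partition into at most $n(l/en)^{C_2}$ blocks such that
\[
 \norm{(1-E_M)T^K}_\lambda\le e^{-c\Xi},\qquad M=e^{10\eta\Xi}.
\]
\end{lemma}
\begin{proof}
Put $\kappa=l/n$, and let $\kappa_0$ be a sufficiently small constant.

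\emph{The case $\kappa\ge\kappa_0$.} Take a large constant $K$, and cut into arcs with lengths in $[4^K,2\cdot4^K)$. Let the blocks be the components of the transpositions in Lemma~\ref{lem:cut}(a). A position at distance at least $2^K$ from the cuts lies in a component of size at least $2^K$. So there are $O(n2^{-K})$ blocks. On a nontrivial irreducible of one block, the factor of $b$ is a product of projections with no common fixed vector. Its norm is less than one. There are only finitely many such situations, so $\norm{(1-E_M)b}\le M^{-c}$.

\emph{The case $\kappa<\kappa_0$.} Let $K$ be the least even integer with $B=2^{K/2}\ge(e/\kappa)^{C_2}$, and use intervals with lengths in $[B,2B)$. Work in $\ell^2(\Zn^l)$, which contains $S^\lambda$. Let $T_S$ be the $K$-step kernel of a set $S$ of labeled cards, extended by zero. Write $p=p_K$, and let $\Pi$ average one coordinate over its interval. Schur's test gives $\norm{p-\Pi p}\le3B^{-1/2}$. Define
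\[
 \widehat T_S=\sum_{S'\subset S}T_{S'}\otimes(-p)^{\otimes(S\setminus S')},\qquad
 Y_S=\sum_{S'\subset S}T_{S'}\otimes(-\Pi p)^{\otimes(S\setminus S')}.
\]
Then
\begin{equation}\label{eq:mobius}
 T^K=\sum_SY_S\otimes(\Pi p)^{\otimes S^c},\qquad
 Y_S=\sum_{A\subset S}\widehat T_A\otimes(p-\Pi p)^{\otimes(S\setminus A)}.
\end{equation}
Fix $S$, and restrict the output to given numbers $k_I$ of particles of $S$ in the intervals. There are at most $8^l$ choices. Let $\rho(x)$ be $2^{-K}$ times the sum of $k_I$ over the intervals meeting the cone of $x$. Then $|S|\le\sum_x\rho(x)\le2|S|$. Call $I$ \emph{dilute} if $\rho(x)\le\kappa^\eta$ whenever the cone of $x$ meets $I$. The other intervals have total length $O(l\kappa^{-\eta})$.

Suppose at most $\eta l$ particles end in dilute intervals. Then at most $e^{3\eta\Xi}$ sets have at most $k_I$ points in every $I$. The group $G$ acts trivially on the range of $\Pi$. Apply Lemma~\ref{lem:labels} to each $T_{S'}$ in the definition of $Y_S$, and to each of its occupancy vectors. This part of $(1-E_M)T^K$ has norm at most $C^le^{-c\eta\Xi}$.

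Otherwise use the second identity in \eqref{eq:mobius}. A term with $|S\setminus A|\ge\eta l/2$ has norm at most $C^l\kappa^{\eta l/4}$. In the other terms, at least $\eta l/2$ particles of $A$ end in dilute intervals. Path families with an isolated particle cancel in $\widehat T_A$. So it remains to bound $N=T_{S'}\otimes p^{\otimes(A\setminus S')}$, restricted by three conditions: no particle is isolated, the occupancies are at most $k_I$, and at least $\eta l/2$ particles end in dilute intervals.

This nonnegative kernel commutes with the label group $\Gamma=\mathfrak S_{S'}\times\mathfrak S_{A\setminus S'}$. Its norm is attained on invariant functions, so
\[
 \norm N^2\le\frac1{|\Gamma|}\sum_{x,y}N(y,x)\sum_{\pi\in\Gamma}N(\pi y,x)
 \le\frac1{|\Gamma|}\sum_{x,y}N(y,x)\prod_{a\in A}\rho(x_a).
\]
We used Lemma~\ref{lem:readers}(b) for $S'$, and bounded a permanent by the product of its row sums for $A\setminus S'$. The right side is at most $e^{4l}$ times the weight of the restriction when the starts are independent with law proportional to $\rho$. List $\lceil\eta l/2\rceil$ particles ending in dilute intervals. Their starts have atoms at most $\kappa^\eta/|S|$. Lemma~\ref{lem:forest} gives $\norm N^2\le(CK)^{2l}\kappa^{\eta^2l/4}$. Since $K=O(\log(1/\kappa))$, all these bounds suffice when $\kappa_0$ is small.
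\end{proof}

A weak contraction is amplified by the following identities. For any $A$ and $E$, put $A_0=(1-E)A$. Then
\begin{equation}\label{eq:pigeon}
 A^r-A_0^r=\sum_{i=1}^rA^{r-i}EA\,A_0^{i-1}=\sum_{i=1}^rA_0^{i-1}EA^{r-i+1}.
\end{equation}

\subsection{Long intervals}
\begin{proposition}[Local symmetry]\label{prop:local}
There are absolute $c_*,\eta>0$ with the following property. Fix $0<a\le1/100$. Put $D=\lfloor n^a\rfloor$ and $K=2\lfloor5ad\rfloor$, and use intervals with lengths in $[2^{K/2},2^{K/2+1})$. There is $\eps_1>0$ such that, if
\[
 l\ge n^{1-\eps_1},\qquad\lambda_1'\le n/2,\qquad k\log(en/k)\le\eta\log h,
\]
then $\norm{(1-E_M)T^{2K}}_\lambda\le h^{-c_*}$ for $M=h^{1/10}$.
\end{proposition}
\begin{proof}
We have $\Xi\le C\log h$. For $l\le n/2$, this follows from $\binom nl\le\binom nkh$. For $l>n/2$, it follows from \eqref{eq:dims}. Suppose $\log h\ge C_0\Xi$, with $C_0$ a large absolute constant. Then apply Lemma~\ref{lem:labels} on $\ell^2(\Omega_l)$, with $\Delta=e^\Xi$, to each of the at most $4^l$ occupancy vectors. This proves the claim, so assume $\log h\le C_0\Xi$.

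Call a factor \emph{negligible} if it is at most $h^{C\sqrt\eta}$. For $\eps_1<a$, this includes $\exp(n^{1-a})$. Realize $S^\lambda$ in the space $\cH$ built with the smaller threshold $D_1=\lceil(en/l)^{1/\eta}\rceil$. The new core has size $k'\le k+\log h/\log D_1\le k+C_0\eta l$. So $(en/k')^{k'}$ is negligible. Apply Lemma~\ref{lem:small}, with $C_2$ so large that the factor $\Delta_N$ of its partition, computed with $D_1$, is at most $e^{\eta l}$. Write $E^0$ for its projection and $K_0$ for its length.

For small $\eps_1$, the first $K$ steps contain as many runs of length $K_0$ as we wish. Use the first identity in \eqref{eq:pigeon}, making the remainder at most $h^{-1}$ on $S^\lambda$. Let $P_\lambda$ be the isotypic projection. For every local type $\vartheta$ of the long intervals,
\[
 \norm{Q_\vartheta T^{2K}P_\lambda}\le h^{-1}+d\max_{v\in\Sn}\norm{Q_\vartheta T^KvE^0}.
\]
By convexity, the last norm squared is at most $\norm{Q_\vartheta\E[\sigma vE^0v^{-1}\sigma^{-1}]Q_\vartheta}$, where $\sigma$ has law $T^K$. Use Lemma~\ref{lem:tensor}(c) and sum over the sets of labeled positions. Up to a negligible factor, $vE^0v^{-1}$ may be replaced by the projection onto one product vector $\phi$ off one set $S$, acting as the identity on labels.

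Place an extra basis vector at the points of $S$, and apply Lemma~\ref{lem:readers}(c). The average is dominated in each block by $\bigotimes_y\rho_y^{1/2}$, where $\rho_y=\sum_{x\notin S}p_K(y,x)\phi_x\phi_x^*$. For $y\in I$, we have $\rho_y\preceq t_I\rho_I$. Here $\rho_I$ is a density, and $t_I\ge1$ is $2^{-K}$ times the number of cones meeting $I$. Since $\sum_I|I|t_I\le n(1+4\cdot2^{-K/2})$, the factor $\prod_It_I^{|I|}$ is negligible. Lemma~\ref{lem:tensor}(a) now gives
\[
 \norm{Q_\vartheta T^{2K}P_\lambda}\le h^{-1}+h^{C\sqrt\eta}h(\vartheta)^{-1/4}.
\]
Use this when $h(\vartheta)\ge h^{1/100}$. Otherwise apply Lemma~\ref{lem:labels} to $Q_\vartheta$, with $\Delta=h^{1/100+C\sqrt\eta}$. Both bounds are fixed negative powers of $h$ when $\eta$ is small. The number of local types is negligible.
\end{proof}

\section{The gain from the hook}\label{sec:hook}
\begin{proposition}\label{prop:hook}
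For every $\eps>0$ there are $0<a\le\min(\eps,1/100)$ and $\eps_1>0$ such that the following holds with $D=\lfloor n^a\rfloor$. If $n-\lambda_1\ge n^{1-\eps_1}$, $\lambda_1'\le n/2$, and $t\ge(2+\eps)d$, then
\[
 f_\lambda\norm{T^t}_{2,\lambda}^2\le h^{-1/2}(en/k)^{Ck}n^{o(k)}\exp(n^{1-a}).
\]
\end{proposition}
\begin{proof}
If $k\log(en/k)>\eta\log h$, use \eqref{eq:transfer}, \eqref{eq:crude}, and H\"older's inequality. Otherwise adopt the notation of Proposition~\ref{prop:local}, and put $B=T^{d+K}$. In this proof, $\Lambda$ denotes a factor $\exp(O(n^{1-2a}\log n))$.

\emph{Product vectors.} Given the set trajectory $Z$ of the labeled cards during $B$, let $M_Z$ be the conditional mean of the action on the other tensor factors. Fix initial and final sets $S,S'$, and product vectors $\phi,\phi'$ on their complements. Starting from $S$, we claim that
\begin{equation}\label{eq:product}
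 \E\big[|\ip{\phi'}{M_ZQ_\theta\phi}|^2;\ Z\text{ ends at }S'\big]\le\Lambda/h.
\end{equation}
For block-diagonal $g$, put $\Phi_Z(g)=\ip{\phi'}{M_Zg^{\otimes(n-k)}\phi}$ if $Z$ ends at $S'$, and $\Phi_Z=0$ otherwise. With $\phi'_y=0$ on $S'$,
\[
 |\Phi_Z(g)|\le\E\Big[\prod_{x\notin S}|\ip{\phi'_{\sigma x}}{g\phi_x}|\Bigm|Z\Big].
\]
The square of the right side is represented by two copies of the unlabeled cards, which share only the coins touched by labeled cards. Each coin still moves at most two unlabeled cards, counting both copies. So the proof of Lemma~\ref{lem:readers}(a) applies. Let $\rho$ and $\rho'$ be the averages of $\phi_x\phi_x^*$ over $x\notin S$ and of $\phi'_y\phi_y'^*$ over $y\notin S'$. By \eqref{eq:onecard} and the arithmetic--geometric mean inequality,
\[
 \E|\Phi_Z(g)|^2\le\prod_{x\notin S}\sum_yp_{d+K}(y,x)|\ip{\phi'_y}{g\phi_x}|^2
 \le\Lambda\,(\tr g^*\rho'g\rho)^{n-k}.
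\]
By adding a vanishing multiple of the identity, we may assume $\rho,\rho'$ invertible. Take $g=\rho'^{-1/2}u\rho_\theta^{1/2}u'\rho^{-1/2}$, where $u,u'$ are independent Haar block-diagonal unitaries. The trace is then one. Write $\Phi_Z(g)=\sum_{\theta'}\tr(\pi_{\theta'}(g)Y_{\theta'})$. Schur orthogonality and Lemma~\ref{lem:tensor}(a) give
\[
 \E_{u,u'}|\Phi_Z(g)|^2\ge\frac{\tr\pi_\theta(\rho_\theta)}{(\dim\mathcal U_\theta)^2}
 \norm{\pi_\theta(\rho)^{-1/2}Y_\theta\,\pi_\theta(\rho')^{-1/2}}_2^2
 \ge\frac{h\,|\tr Y_\theta|^2}{(\dim\mathcal U_\theta)^3}.
\]
Since $\tr Y_\theta=\ip{\phi'}{M_ZQ_\theta\phi}$, this proves \eqref{eq:product}.

\emph{Conclusion.} Let $E,E'$ be conjugates of $E_M$ by permutations. Dominate them by projections $Q,Q'$ as in Lemma~\ref{lem:tensor}(c), and put $F(Z)=\norm{Q'M_ZQ_\theta Q}_2$. By \eqref{eq:product}, $\E(F^2\mid Z_0)\le\binom nk\Lambda M^2/h$. Equations \eqref{eq:transfer}, \eqref{eq:blocks}, and \eqref{eq:fourth} yield
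\begin{equation}\label{eq:EBE}
 f_\lambda\norm{E'BE}_{4,\lambda}^4\le\binom nk^3n^{o(k)}\Lambda\,h^{-3/5}.
\end{equation}
Put $A=T^{2K}$ and $r=\lceil1/c_*\rceil$. In $A^rBA^r$, expand the right factor by the first identity of \eqref{eq:pigeon}, and the left factor by the second. The remainders have norm at most $h^{-1}$, so \eqref{eq:crude} controls their terms. In each of the other $r^2$ terms, the powers of $A$ between $B$ and the projections are averages of permutations. So \eqref{eq:EBE} applies. Finally $\norm{(A^rBA^r)^2}_2^2\le\norm{A^rBA^r}_4^4$, and $2d+(8r+2)K\le(2+\eps)d$ for small $a$.
\end{proof}

\section{The gain from the core}\label{sec:core}
\begin{proposition}\label{prop:core}
Fix $0<a\le1/100$ and put $D=\lfloor n^a\rfloor$. There are $\gamma,C>0$ such that, for every sufficiently small fixed $\beta>0$, every $\lambda$, and every $t\ge(2+a)d$,
\[
 f_\lambda\norm{T^t}_{2,\lambda}^2\le\big(h\,n^{\beta k}\exp(n^{1-\beta})\big)^C\,n^{-\gamma k}.
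\]
\end{proposition}
In this section, $\lesssim$ means an inequality up to an absolute power of $h\,n^{\beta k}\exp(n^{1-\beta})$. Note that
\begin{equation}\label{eq:binom}
 (en/k)^k\le n^{\beta k}\exp(n^{1-\beta}).
\end{equation}
By \eqref{eq:crude}, we may assume $k\ge\sqrt n$. Put $\eta=a/100$, $m=\lfloor\eta d\rfloor$, and $s=d-m$. Choose $\delta$ small compared with $\eta^2$, put $\zeta=\delta^3$, and choose $\gamma$ small compared with $\eta\zeta$. We work in $\cH_\theta$. By \eqref{eq:transfer}, it suffices to prove
\[
 \norm{RBAT^dP_\tau}_2^2\lesssim n^{-\gamma k},\qquad R=A=T^m,\quad B=T^d.
\]

\subsection{Flattening the middle steps}
Cut $A=b'\nu'$ into arcs of length about $2^mn^\beta$. Lemma~\ref{lem:cut}(c) and \eqref{eq:fourth} give $\norm{b'}_4^4\lesssim(n2^{-m})^k$. Delete the singular values of $b'$ below $n^{-\gamma k}$, obtaining $b''$. By \eqref{eq:crude} and H\"older's inequality, this changes the product by $\lesssim n^{-\gamma k}$ in the norm $\norm\cdot_2$.

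The operator $b''$ commutes with relabeling. So each of its blocks recurs $k!$ times, in distinct rows and columns, and has norm at most $\norm{b''}_1/k!\le n^{3\gamma k}\norm{b'}_4^4/k!$. Thus $A'=b''\nu'$ satisfies
\begin{equation}\label{eq:flat}
 \norm{A'(z,x)}\lesssim n^{3\gamma k}2^{-mk}.
\end{equation}
The block vanishes unless $z_i=2^mx_i+O(2^mn^\beta)$ for every label $i$.

Next cut the last $s$ steps of $T^d$ as $T^s=b\nu$, using $q=\lfloor2^mn^{-\beta}\rfloor$ nearly equal arcs. It remains to bound $\norm{RBA'bP_\tau}_2$. Call the arc containing $x_i$ the \emph{color} $c_i$ of card $i$, and let $k_J$ count the cards of color $J$. As above, $\norm b_{4,\Omega_k}^4\lesssim q^k$. This quantity is a sum over colorings. Each feasible vector $(k_J)$ arises from $k!/\prod_Jk_J!\gtrsim q^k$ colorings, because $k_J\le2n/q$. Hence
\begin{equation}\label{eq:columns}
 \prod_J\norm{b_J}_{4,\Omega_{k_J}(J)}^4\lesssim1,
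\end{equation}
where $\Omega_{k_J}(J)$ denotes the tuples in $J$. Every factor is at least one.

Decompose $P_\tau$ according to the types $\tau_J$ of the groups permuting the labels of each color. The number of possibilities is $\lesssim1$. Fix one, with projection $P$. By Frobenius reciprocity and \eqref{eq:dims},
\[
 \prod_Jf_{\tau_J}\ge f_\tau q^{-k}\gtrsim n^{ak/2}.
\]
Call a set $\cJ$ of colors \emph{rich} if $\sum_{J\in\cJ}\log f_{\tau_J}\ge\frac\delta2\sum_J\log f_{\tau_J}$. Put $b_\cJ=\prod_{J\in\cJ}b_J$. This operator preserves the coloring and the positions of cards of other colors. On each resulting subspace, its fourth moment is $\lesssim1$ by \eqref{eq:columns}. Its singular values on the given label types have multiplicity at least $\prod_{J\in\cJ}f_{\tau_J}$. So for rich $\cJ$,
\begin{equation}\label{eq:reserve}
 \norm{b_\cJ P}^2\lesssim n^{-a\delta k/8}.
\end{equation}
We call the cards with colors in $\cJ$ \emph{reserved}, and write $k_0$ for their number.

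\subsection{Choosing the reserved colors}
Expand $RBA'$ as a sum over its initial tuple $x$ and the labeled path family of $B$. Consider the graph of meetings in the first $s$ steps of $B$, whose degrees are at most $d$. A card \emph{clashes} if another card within distance two has its color. A term is \emph{spread} if at most $\zeta k$ cards clash and every $k_J\le\zeta k$.

For a spread term there are a rich set $\cJ$ and at most $2\zeta k$ \emph{exceptional} cards such that
\begin{equation}\label{eq:admissible}
 \begin{minipage}{0.8\linewidth}
 $k_0\le2\delta k$, and, after the exceptional cards are deleted, no edge is monochromatic and every card has at most $2\delta d$ reserved neighbors.
 \end{minipage}
\end{equation}
To see this, include each color with probability $\delta$. The set is rich with probability at least $\delta/2$. By Chebyshev's inequality, $k_0>2\delta k$ has probability at most $\zeta/\delta=\delta^2$. The nonclashing neighbors of a card have distinct colors, so more than $2\delta d$ of them are reserved with probability at most $e^{-\delta d/3}$. Declare such cards, and the clashing ones, exceptional.

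Assign one such $\cJ$ to each spread term. Put the other terms in a separate class, with $\cJ=\varnothing$.

We refine the classes once more. Let $w_i$ be the word of card $i$ in the first $s$ steps of $B$. It differs from $\lfloor2^dx_i/n\rfloor$ by $O(n^\beta)$ modulo $2^s$. Only $O(n^\beta)$ positions of one color share a value of the latter residue. Record the offset, and the index of $x_i$ among those positions. In a refined class we then have $x_i=\psi_i(c_i,w_i)$, where $\psi_i(c_i,\cdot)$ is an injective partial map. The number of classes is $\lesssim1$.

Let $\Theta$ be the sum of the terms in one class. Then
\[
 \norm{\Theta bP}_2\le\norm{\Theta b_{\cJ^c}}_2\norm{b_\cJ P}.
\]
Since $7\eta<a/8$, the next lemma and \eqref{eq:reserve} prove Proposition~\ref{prop:core}.

\begin{lemma}[The cost of reserving colors]\label{lem:hole}
For a spread class, $\norm{\Theta b_{\cJ^c}}_2^2\lesssim n^{(6\gamma+7\eta\delta)k}$. For any other class, $\norm{\Theta b}_2^2\lesssim n^{(6\gamma-\eta\zeta/4)k}$.
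\end{lemma}

\subsection{Proof of Lemma~\ref{lem:hole}}
\paragraph{Reduction to words.}
Let $v$ have law $R^*R$. Run two independent replicas of $B$ backward, from $y$ and from $vy$. Put
\[
 Y(w,w')=2^{-mk}\sum_{y\in\Omega_k}\mathbb P(\text{the two replicas have words }w,w').
\]
Let $Y_c$ be its restriction to pairs in which both replicas, with coloring $c$, belong to the class. For $J\notin\cJ$, let $X_J(w,w')$ be the kernel of $b_Jb_J^*$ on the cards of color $J$, evaluated at the positions $\psi_i(J,w_i)$ and $\psi_i(J,w'_i)$. Set it to zero where these are undefined. Put
\[
 X_c=\prod_{J\notin\cJ}X_J\prod_{i\text{ reserved}}\1\{w_i=w'_i\}.
\]
Expand the trace, use \eqref{eq:flat}, and bound the other blocks by their scalar kernels. Since $q\le2^m$,
\begin{equation}\label{eq:words}
 \norm{\Theta b_{\cJ^c}}_2^2\lesssim n^{6\gamma k}\,\E_c\ip{Y_c}{X_c},
\end{equation}
where the colors are independent and uniform. By \eqref{eq:columns}, $\norm{X_c}_2\lesssim n^{k_0/2}$. A start is compatible with at most two words, and a word with at most $3\cdot2^m$ starts. So
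\begin{equation}\label{eq:Y}
 \norm Y_2\le6^k\,\E_v\norm{B^*vB}_{2,\Omega_k}\le6^k\norm B_{4,\Omega_k}^2\lesssim1.
\end{equation}

\paragraph{Rare colorings.}
Suppose a condition on $c$ has probability at most $p$ for every pair of path families. Let $Y'_c$ be the corresponding restriction of $Y$. Then $\E_c\norm{Y'_c}_2^2\le\E_c\ip{Y'_c}Y\le p\norm Y_2^2$. So these terms contribute $\lesssim p^{1/2}n^{\delta k}$ to the expectation in \eqref{eq:words}, and $\lesssim p^{1/2}$ if $\cJ=\varnothing$.

Take a graph of degree at most $d^2$. If $r$ cards have a neighbor of their own color, there is a monochromatic forest with at least $r/2$ edges. This has probability at most $2^k(d^2/q)^{r/2}$. Also, $\max_Jk_J>\zeta k$ has probability at most $2^kq^{1-\zeta k}$. This proves the second assertion of the lemma.

Now take a spread class. A \emph{link} from $i$ to $i'$ consists of a step and a card that meets $i$ in replica $1$ and $i'$ in replica $2$ at that step. Discard the terms in which at least $\eta k$ cards $i$ have a link to some $i'\ne i$ of the same color. They contribute $\lesssim n^{(\delta-\eta^2/4)k}\le1$.

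\paragraph{Repeated meetings.}
Suppose there is a link from $i$ to itself at a step $j>m+2$. Then $i$ and one of its neighbors in replica $1$ lie within $n2^{-m}$ of each other in $vy$. Fix replica $1$, and let $p$ be the probability over $v$ that at least $\eta k$ cards are this close to a neighbor.

On that event there is a forest of stars, formed by such pairs, with $\lceil\eta k/2\rceil$ leaves. It can be chosen in $d^{O(k)}$ ways. The permutation $v$ ends with $m$ backward steps, which put a card in a given arc of length $3n2^{-m}$ with probability $O(2^{-m})$. By Lemma~\ref{lem:readers}(b) and a union bound over $2^m$ arcs, a star with $r$ leaves has probability at most $C^r2^{-mr}$. Lemma~\ref{lem:readers}(a) then gives $p\lesssim n^{-\eta^2k/4}$.

Let $B_v$ be the restriction of $B$ to the path families for which the event holds. Expanding the fourth power gives $\E_v\norm{B_v}_4^4\le(\max p)\norm B_4^4$ on $\Omega_k$. As in \eqref{eq:Y}, these terms contribute $\lesssim n^{(\delta-\eta^2/16)k}\le1$. Discard them too.

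\paragraph{The remaining terms.}
Fix $c$, $y$, and $v$. Reveal the replicas backward, one step at a time. For $J\notin\cJ$, let $V_J^2$ be the mean of $X_J^2$ when the unrevealed digits of the words are filled in by independent fair bits.

At one of the $s$ steps that produce digits, form a graph whose vertices are the occupied switches of both replicas. Each reserved card is an edge joining its two switches. The components are paths and cycles. A path has exactly two places not taken by reserved cards. Call a component \emph{defective} if it is a cycle, or if these two places hold cards of one color.

With $r$ cycles, the reserved cards all get equal digits in the two replicas with probability at most $2^{r-k_0}$. Given this, the coins reduce to one fair bit per component, and each bit is read by at most two colors. The new digits of color $J$ have density at most $2^{r_J}$ relative to fair bits, where $r_J$ counts its defective paths. By Theorem~\ref{thm:ext}(i),
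\[
 \E\Big[\1\{\text{reserved digits agree}\}\,2^{-\#\text{defective}}\prod_JV_J^{\rm new}\Bigm|\text{revealed steps}\Big]\le2^{-k_0}\prod_JV_J.
\]
Suppose every remaining term has at most $N$ defective components in all. Iterating, and summing over $y$, bounds their contribution to $\ip{Y_c}{X_c}$ by
\[
 2^{-mk}n^k\cdot2^N2^{-sk_0}\prod_{J\notin\cJ}2^{-sk_J}\norm{b_J}_{4,\Omega_{k_J}(J)}^2\lesssim2^N.
\]

It remains to count, using \eqref{eq:admissible} in both replicas.
\begin{itemize}
\item A defective component with no reserved card is a monochromatic meeting. There are $O(\zeta kd)$ of these.
\item A component with at least two reserved cards contains a meeting of two of them. There are $O(\delta^2kd)$ of these.
\item A defective component with one reserved card is a link from $i$ to $i'$ with $c_i=c_{i'}$. There are $O(\zeta kd)$ in which $i$ or the reserved card is exceptional in replica $1$, and at most $2\delta k(m+2)$ at steps $j\le m+2$. For the rest, the two discarded events leave at most $2\eta k$ choices of $i$. Each has at most $2\delta d$ such links.
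\end{itemize}
Thus $N\le(6\eta+O(\delta))\delta kd\le7\eta\delta kd$. This completes the proof. \qed

\section{Cutoff and its scope}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eps>0$ and let $t\ge(2+\eps)d$. Take $a$ and $\eps_1$ from Proposition~\ref{prop:hook}. If $\lambda'_1>n/2$, Young's rule shows that $S^\lambda$ has no vector fixed by $n/2$ disjoint transpositions. So $T$ vanishes on $S^\lambda$.

Suppose $\lambda_1'\le n/2$ and $n-\lambda_1\ge n^{1-\eps_1}$. Take a geometric mean of Propositions~\ref{prop:hook} and~\ref{prop:core}, with a small fixed weight on the second. Using \eqref{eq:binom}, we obtain
\[
 f_\lambda\norm{T^t}_{2,\lambda}^2\le h^{-1/4}\,n^{(C\beta-\gamma')k}\exp(Cn^{1-\beta}),
\]
where $C$ and $\gamma'>0$ do not depend on $\beta$. Fix $\beta$ with $C\beta<\gamma'$. Then decrease $\eps_1$ so that $\eps_1<\min(\beta,\eps,1/4)$. By \eqref{eq:dims}, the right side is at most
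\[
 (2^kh)^{-1/4}\exp(Cn^{1-\beta})\le\exp(-cn^{1-\eps_1}).
\]
There are at most $e^{3\sqrt n}$ diagrams, so the sum of these terms is negligible.

For $1\le l\le n^{1-\eps_1}$, at most $2^l$ diagrams have $n-\lambda_1=l$. By Proposition~\ref{prop:sparse}, each contributes at most $n^{-cl}$ to \eqref{eq:planch}. This proves the upper bound, since $d=\log_2n+O(1)$ and $\eps$ is arbitrary.

The support of $\mu_t$ has at most $2^{tn/2}$ elements, and $n!\ge(n/e)^n$. This standard count gives the lower bound, and also shows that $H_n(t)\to\infty$ for $t\le2\log_2n-3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:entropy}]
The support count gives $H_n(t)\ge\log n!-\frac12tn\log2$. The entropy of a random walk on a group is concave in time, because its increment is the mutual information between the first step and the current state. So $H_n$ is convex. It equals $\log n!$ at time zero and tends to zero at time $(2+\eps)\log_2n$. This gives the matching upper bound.
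\end{proof}

The upper estimate has an unspecified error $o(\log n)$, while the lower estimate is within three steps of $2\log_2n$. We do not know whether the window is bounded, and we obtain no limit profile. The constants are not useful for a physical deck. The theorem also makes no claim about separation or $L^\infty$ distance at time $2\log_2n$.

\appendix
\section{Guide to dependencies}
Apart from Theorem~\ref{thm:ext} and standard matrix-norm inequalities, we use only textbook representation theory \cite{FH}. This consists of the branching, Young, and Littlewood--Richardson rules, the hook and Weyl formulas, Schur--Weyl duality, and Schur orthogonality.

Proposition~\ref{prop:z} is the source of the constant $2$, and enters only through Proposition~\ref{prop:fourth}. Propositions~\ref{prop:sparse}, \ref{prop:hook}, and~\ref{prop:core} each use that fourth-moment bound, and none uses another. Lemma~\ref{lem:tail} and the operator concavity theorem are needed only for Proposition~\ref{prop:local}.

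\end{document}
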